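\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thmIntro}{Theorem}
\newtheorem{corIntro}[thmIntro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\NF}{\mathbf{F}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\ind}[1]{\mathrel{\downarrow_{#1}}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Forking and amalgams in the models of the free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe forking independence in all models of the theory of non abelian free groups. Two models are independent over a common elementary subgroup exactly when they generate an elementary subgroup which is their amalgamated product, with centralizers made abelian. This also settles a problem of Pillay on amalgams of models.
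\end{abstract}

\section{Introduction}

The subject of this paper is forking independence in arbitrary models of the first-order theory $T_{fg}$ of non abelian free groups.

Every stable theory carries a canonical independence relation, due to Shelah, and in the classical algebraic examples it is a form of free amalgamation. For instance, two algebraically closed fields $K_1,K_2$ are independent over a common algebraically closed subfield $k$ when the ring they generate is $K_1\otimes_kK_2$. It matters that this description holds in every model, since stability theory is carried out in saturated ones.

Sela \cite{SelaStab} proved that $T_{fg}$ is stable. Perin and Sklinos \cite{PS1} showed that two tuples of a free group of finite rank are independent over a free factor $A$ exactly when a decomposition $\F'*A*\F''$ puts one in $\F'*A$ and the other in $A*\F''$. They used JSJ decompositions to treat the parameter sets which lie in no proper free factor, and later all parameter sets \cite{PS2}. These results concern tuples of a finitely generated free group. The last section of \cite{PS1} points out that the sequences which witness forking generally lie in saturated models, and that such models were not understood. Our aim is to describe forking there.

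Centralizers of non trivial elements are abelian in every model of $T_{fg}$, so we adjust the amalgamated product accordingly. If $M$ is a common subgroup of $N_1$ and $N_2$, we set
$$N_1\otimes_MN_2:=(N_1*_MN_2)\,\big/\,\big\langle\!\big\langle\,[C_{N_1}(m),C_{N_2}(m)]\ :\ m\in M\setminus\{1\}\,\big\rangle\!\big\rangle .$$
Let $\MM$ be a monster model of $T_{fg}$. Our first main result is the following.

\begin{thmIntro}\label{ForkIntro}
Let $M$ be a small elementary subgroup of $\MM$, and let $b,c$ be tuples in $\MM$. Then $b$ and $c$ are independent over $M$ if and only if some elementary subgroup of $\MM$ decomposes as $N_1\otimes_MN_2$, where $N_1,N_2$ are elementary extensions of $M$ with $b\in N_1$ and $c\in N_2$.
\end{thmIntro}

The elementary subgroups of a free group of finite rank are its non abelian free factors \cite{Perin}, and $(\F'*A)\otimes_A(A*\F'')=\F'*A*\F''$. So the picture found by Perin and Sklinos persists in all models, with only the correction forced by centralizers.

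Theorem \ref{ForkIntro} comes from our second result, which says that the class of models is closed under this amalgamation.

\begin{thmIntro}\label{AmalgamIntro}
Let $M$ be any model of $T_{fg}$, and let $N_1,N_2$ be elementary extensions of $M$. Then the natural maps $N_i\to N_1\otimes_MN_2$ are elementary embeddings, and their images are independent over $M$.
\end{thmIntro}

Pillay \cite[Problem 4.2]{PillayFork} asked whether $N_1*_MN_2$ is an elementary extension of its factors. Theorem \ref{AmalgamIntro} gives the complete answer: it is, unless some non trivial element of $M$ has a strictly larger centralizer in each of $N_1,N_2$ than in $M$ (Corollary \ref{PillayCor}).

Forking over an arbitrary set reduces to forking over models by standard arguments. In this way we also get explicit groups containing the sequences which witness it.

\begin{corIntro}\label{SetsIntro}
Let $A$ be a small subset of $\MM$ and let $b,c$ be tuples.
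\begin{itemize}
\item[(i)] $b$ and $c$ are independent over $A$ if and only if, for every small elementary subgroup $M\supseteq A$, the condition of Theorem \ref{ForkIntro} holds for $c$ and some realization of $tp(b/Ac)$.
\item[(ii)] A formula $\phi(x,c)$ forks over $A$ if and only if there are $M\prec N\prec\MM$ with $A\subseteq M$ and $c\in N$, and $k<\omega$, such that $\bigwedge_{i\le k}\phi(x,c_i)$ has no solution in the $k$-fold amalgam $N\otimes_M\dots\otimes_MN$. Here $c_i$ is the copy of $c$ in the $i$-th factor.
\end{itemize}
\end{corIntro}

The proof has two parts. We first show that in ultrapowers of free groups, and in certain other groups of words, a subgroup which contains the generators and is closed under subwords is elementary (Theorem \ref{Full}). To do so we take a shortest solution of a formula and look at it in the real tree of its own scale. We then shorten it by isomorphisms which, by induction on the number of quantifiers, preserve the formula. In the second part we use stability, and another argument by minimal length, to bring the parameters needed to solve a formula down to $M$.

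The closest earlier result on arbitrary models is Sela's work on free products \cite{SelaProd}, which implies that a free product of two models is a model. The countable models with cyclic centralizers are studied in \cite{KN}. Amalgams of two towers in which abelian subgroups are made to commute appear as the duo limit groups of \cite{SelaStab}. Our method builds on the shortening argument of Rips and Sela \cite{RS}, on Merzlyakov's words without repetitions \cite{Merz}, and on Poizat's use of the finite cover property for pairs of models \cite{Poizat}.

Section \ref{Stab} recalls the model theory we need. Section \ref{Words} introduces groups of words and gives a normal form in their amalgams. Section \ref{Trees} contains the geometric part of the argument, which is used in Section \ref{Elem} to produce elementary subgroups. The main results are proved in Section \ref{Main}, and Section \ref{Rem} contains examples and remarks.

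\section{Background on forking independence}\label{Stab}

Let $\F$ be the free group on a countably infinite basis, and $\F_n$ the subgroup generated by the first $n$ letters. Single letters may denote finite tuples. A \emph{model} is a small elementary subgroup of $\MM$, and $a\ind{A}b$ means that $a$ and $b$ are independent over $A$. All ultrafilters are countably incomplete.

We use three known results about $T_{fg}$.

\begin{thm}\label{Known}
\begin{itemize}
\item[(i)] \cite{KM,SelaVI} For $n\ge2$ we have $\F_n\prec\F$.
\item[(ii)] \cite{SelaStab} $T_{fg}$ is stable.
\item[(iii)] \cite{Sklinos} $T_{fg}$ does not have the finite cover property. That is, for each formula $\phi(x,y)$ there is $q<\omega$ such that a set of instances $\phi(x,a)$ is consistent as soon as any $q$ of them are.
\end{itemize}
\end{thm}

The following facts hold in every stable theory (see \cite[Chapter 1]{PillayBook}).

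\begin{fact}\label{Forking}
Let $M$ be a model.
\begin{itemize}
\item[(i)] Types over $M$ are stationary, and $a\ind{M}A$ if and only if every formula of $tp(a/MA)$ has a solution in $M$.
\item[(ii)] For each $\phi(x,y)$ there is a formula $\delta(y,u)$, not depending on $M$, with the following property. For every $a$ there is $e\in M$ such that $\phi(a,b)\Leftrightarrow\delta(b,e)$ whenever $b\ind{M}a$. We call $\delta(y,e)$ the $\phi$-definition of $tp(a/M)$.
\item[(iii)] A formula which does not fork over $A$ has a solution in every model containing $A$. If $tp(a/A)$ is stationary and $(a_i)_{i<\omega}$ is an independent sequence of its realizations, then $\phi(x,a)$ forks over $A$ if and only if $\{\phi(x,a_i):i<\omega\}$ is inconsistent.
\item[(iv)] If $M\prec N$ and $a\ind{M}N$, then some ultrapower of $N$ embeds elementarily in $\MM$ over $N$ in such a way that the corresponding ultrapower of $M$ contains $a$.
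\end{itemize}
\end{fact}

A subgroup $H\le G$ is \emph{$k$-elementary} if $\Pi_k$ formulas with parameters in $H$ have the same truth value in $H$ and in $G$. All subgroups are $0$-elementary. Suppose $H$ is $k$-elementary, and every non empty subset of $G^n$ defined by a $\Pi_k$ formula over $H$ meets $H^n$. Then $H$ is $(k+1)$-elementary.

\section{Groups of words}\label{Words}

\subsection{Definitions}

A \emph{nonstandard free group} $\NF$ is an ultrapower of $\F$. Its elements are reduced words $u$ whose length $\|u\|$ is a nonstandard integer, and they are the vertices of a nonstandard Cayley tree. The usual combinatorics of words transfers to $\NF$. In particular the centralizer $C(u)$ of $u\ne1$ is abelian and malnormal, and consists of the nonstandard powers of the root of $u$. Two elements commute if their axes share a segment longer than the sum of their translation lengths.

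We write $u\wedge v$ for the longest common initial segment of $u$ and $v$, and $u\circ v$ for a product without cancellation. When working in a subgroup $K\le\NF$, we call $v$ a \emph{subword} of $u$ if $u=p\circ v\circ q$ with $p,v,q\in K$. It is a \emph{prefix} if $p=1$.

\begin{defi}
A \emph{word group} is a subgroup $K$ of a nonstandard free group, with a symmetric generating set $\Sigma\ni1$, satisfying the conditions below. Here $|u|\in\mathbb N$ is the word length with respect to $\Sigma$.
\begin{itemize}
\item[(W1)] If $u,v\in K$, then $u\wedge v\in K$.
\item[(W2)] Subwords of elements of $\Sigma$ lie in $\Sigma$.
\item[(W3)] If $\beta\in K\setminus\{1\}$ is cyclically reduced and $a\in K$ lies on its axis, then $a=cr$, where $c\in C_K(\beta)$ and $r$ is a prefix of $\beta$ or of $\beta^{-1}$.
\item[(W4)] There are $t\in K$ with $|t|$ arbitrarily large such that, whenever $g\in K\setminus\{1\}$ and $[1,t]\cap g[1,t]=[p,q]$, we have $p^{-1}q\in\Sigma$.
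\end{itemize}
\end{defi}

Condition (W1) is the regularity condition of \cite{MRS}. It says that $K$ contains the median of any three of its points. The basic example of a word group is $\F$, with $\Sigma$ consisting of $1$, the letters and their inverses. For (W4), take products of distinct letters. A word group remains one if we add to $\Sigma$ all subwords of finitely many elements and of their inverses, since lengths change by a bounded factor.

By (W1) and (W2), performing the cancellations turns a product of $n$ elements of $\Sigma$ into a product without cancellation of at most $n$ elements of $\Sigma$. Cutting such a product in two gives
\begin{equation}\label{Additive}
|u|,|v|\le|u\circ v|\qquad\text{and}\qquad |u|+|v|-1\le|u\circ v|\le|u|+|v|.
\end{equation}

From now on $G$ denotes an ultraproduct of word groups, and $\Sigma$ the ultraproduct of their generating sets. Nonstandard free groups are examples, and so are ultrapowers of $G$. The group $G$ lies in a nonstandard free group, and $|\cdot|$ now takes nonstandard values. The length of a tuple is the maximal length of its entries.

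We call a set \emph{internal} if it is definable, with parameters, from the group law, $\wedge$ and $|\cdot|$. The word ``formula'' always refers to the language of groups. A non empty internal set has a shortest element, which remains shortest in every ultrapower of $G$. Moreover $G$ is $\aleph_1$-saturated for internal sets.

\begin{defi}
A subgroup $H\le G$ containing $\Sigma$ is \emph{full} if it is closed under subwords. It is \emph{convex} if $v\in H$ and $|u|\le|v|$ imply $u\in H$.
\end{defi}

Convex subgroups are full by (\ref{Additive}).

\subsection{Germs and normal forms}

Fix a convex subgroup $B\le G$. For $u,v\in G\setminus B$, we write $u\approx v$ if $u\wedge v\notin B$. This is an equivalence relation, preserved by left multiplication by $B$, and $u\beta\approx u$ for $\beta\in B$. If $u^{-1}\not\approx v$, the word cancelled in $uv$ lies in $B$, so $uv\approx u$.

An expression $\beta_0h_1\beta_1\cdots h_n\beta_n$ with $\beta_i\in B$ and $h_i\notin B$ is \emph{reduced} if $h_i^{-1}\not\approx\beta_ih_{i+1}$ for $0<i<n$. By induction, all words cancelled in it lie in $B$. If $n\ge1$, its value is $\approx\beta_0h_1$, so it is not in $B$.

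\begin{lemma}\label{Germs}
Let $\beta\in B\setminus\{1\}$ and $u\in G\setminus B$.
\begin{itemize}
\item[(i)] If $\beta u\approx u$, then $\{\beta'\in B:\beta'u\approx u\}=C_B(\beta)$.
\item[(ii)] We can write $u=cv$, where $c\in C(\beta)$ lies in every convex subgroup containing $B$ and $u$, and either $v\in B$, or $\beta v\not\approx v$ and $v^{-1}\approx u^{-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Conjugating by $\beta\wedge\beta^{-1}\in B$, we may assume that $\beta$ is cyclically reduced. The projection $a$ of $u$ to the axis of $\beta$ is the median of $\beta^{-1}u,u,\beta u$, so $a\in G$. Write $u=a\circ e$, and $a=cr$ as in (W3), so that $r\in B$.

If $a\notin B$, then $\beta u\approx\beta a=a(r^{-1}\beta r)\approx u$. The paths from $1$ to $u$ and to $\beta u$ leave the axis at different points, so $u\wedge\beta u$ is a prefix of $a$. Thus $\beta u\approx u$ if and only if $a\notin B$. The projection of $v=c^{-1}u=r\circ e$ to the axis is $r\in B$, and (ii) follows.

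Suppose $\beta u\approx u$ and let $\beta'\in B\setminus\{1\}$. If $\beta'$ commutes with $\beta$, it has the same axis, so $\beta'u\approx u$. Conversely suppose $\beta'u\approx u$. By the criterion above, the two axes share a segment $[x,y]\subseteq[1,u]$ with $x\in B$ and $y\in G\setminus B$. As $x^{-1}y$ is not a prefix of $x^{-1}\beta^{\pm2}x\in B$, this segment is longer than twice the translation length of $\beta$. The same holds for $\beta'$, so the two elements commute.
\end{proof}

Let $G^\sharp$ be an ultrapower of $G$, and let $M$ be a convex subgroup of $G$. We set
$$M^+=\{g\in G^\sharp:\ |g|<|h|\text{ for all }h\in G\setminus M\}.$$
Every $h\in G\setminus M$ has a prefix outside $M$ of at most half its length, so $M^+$ is a convex subgroup of $G^\sharp$. It contains the ultrapower of $M$, and $M^+\cap G=M$. In the next proposition $\approx$ is taken with respect to $M^+$.

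\begin{prop}\label{Normal}
\begin{itemize}
\item[(i)] Let $h,h'\in G\setminus M$ and $\beta\in M^+$ satisfy $h\approx\beta h'$. Then there is $m\in M$ with $h\approx mh'$, such that either $\beta=m$, or $m^{-1}\beta$ commutes with some $m_0\in M\setminus\{1\}$ satisfying $m_0h'\approx h'$.
\item[(ii)] Let $N\supseteq M$ be a convex subgroup of $G$. Every element of $N\otimes_MM^+$ has a reduced expression $\beta_0h_1\cdots h_n\beta_n$ with $\beta_i\in M^+$ and $h_i\in N\setminus M$. In particular the natural map $N\otimes_MM^+\to\gen{N,M^+}$ is an isomorphism.
\end{itemize}
\end{prop}

\begin{proof}
(i) There is $u\in G\setminus M$ with $|h\wedge\beta h'|\ge|u|$. Let $m\in G$ be shortest such that $|h\wedge mh'|\ge|u|$. Then $|m|\le|\beta|$, so $m\in M$, and $m^{-1}\beta h'\approx h'$. If $m^{-1}\beta\ne1$, the same argument gives $m_0\in M\setminus\{1\}$ with $m_0h'\approx h'$. It commutes with $m^{-1}\beta$ by Lemma \ref{Germs}(i).

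(ii) Take an expression with $n$ minimal. In any such expression $h_i\notin M$, and $\beta_i\notin M$ for $0<i<n$. We make it reduced at $i=n-1,\dots,1$ in turn.

Suppose $h_i^{-1}\approx\beta_ih_{i+1}$. By (i), $\beta_i=mc$ with $m\in M$ and $c\in C(m_0)\setminus M$, for some $m_0\in M\setminus\{1\}$. Write $h_{i+1}=av$ with $a\in C_N(m_0)$, as in Lemma \ref{Germs}(ii). In $N\otimes_MM^+$ we have
$$h_i\,\beta_i\,h_{i+1}=(h_ima)\,c\,v .$$
By minimality $v\notin M$. Thus $v^{-1}\approx h_{i+1}^{-1}$, and the expression is still reduced to the right of $i$. If it were not reduced at $i$, then (i) would give $c\in m'C(m_0')$ with $m',m_0'\in M$, $m_0'\ne1$ and $m_0'v\approx v$. Since $m_0v\not\approx v$, the centralizers of $m_0$ and $m_0'$ intersect trivially. Then $c$ is the only element of $C(m_0)\cap m'C(m_0')$, so $c\in G\cap M^+=M$, a contradiction.
\end{proof}

\subsection{Amalgams as word groups}

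The following example is the reason for the generality of our definition.

\begin{prop}\label{AmalgamWord}
Let $M$ be a proper convex subgroup of a nonstandard free group $\NF$, and let $\NF^\sharp$ be an ultrapower of $\NF$. Then $K=\gen{\NF,M^+}$, with the generating set $\Sigma_K=M^+\NF M^+$, is a word group.
\end{prop}

\begin{proof}
Let $\Lambda$ be the ring of nonstandard integers of $\NF$. Let $\Delta$ be the convex additive subgroup of $\Lambda^\sharp$ generated by the lengths of elements of $M^+$. Consider a reduced expression $g=\beta_0h_1\cdots h_n\beta_n$ of an element of $K$. The words cancelled in it have length in $\Delta$, so $\|g\|\equiv\sum\|h_i\|$ modulo $\Delta$. Hence $\|g\|\in\Lambda+\Delta$. For the same reason:

\smallskip\noindent
$(*)$ If $n\ge1$, an initial segment of $g$ whose length is in $\Lambda+\Delta$ lies in $\beta_0h_1\cdots\beta_{i-1}pM^+$, for some $i$ and some initial segment $p\in\NF$ of $h_i$. In particular, for every $n$, such an initial segment lies in $K$.
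\smallskip

Condition (W2) follows from the case $n\le1$. If an element of $\Lambda+\Delta$ is even, we can take both summands even by transferring $1$ from one to the other, so its half lies in $\Lambda+\Delta$. As $2\|u\wedge v\|=\|u\|+\|v\|-\|u^{-1}v\|$, we get (W1).

For (W3), let $s$ be the root of $\beta$ in $\NF^\sharp$. Inverting $\beta$ if necessary, write $a=s^k\circ r$, where $r$ is a proper initial segment of $s$. If $\|a\|$ is at most a standard multiple of $\|\beta\|$, we can take for $c$ a standard power of $\beta$. If $s\in M^+$, then $r\in M^+$ and we take $c=ar^{-1}$. In the remaining case, some $h_i$ in a reduced expression of $a$ is infinitely longer than $s$. Its middle third is an element of $\NF$ which occurs in $a$, so its least period is $\|s\|$. Hence $\|s\|\in\Lambda$. Write $\|a\|=x+y$ with $x\in\Lambda$ and $y\in\Delta$. As $\|s\|\notin\Delta$, the integer $k$ differs by at most $1$ from $\lfloor x/\|s\|\rfloor$. So $\|s^k\|\in\Lambda$, and $c=s^k$ lies in $K$ by $(*)$.

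For (W4), choose distinct letters $x_1,\dots,x_n$ of $\NF^\sharp\setminus\NF$, a letter $y$ of $\F$, and $\mu>0$ with $y^\mu\in\NF\setminus M$. Let $t=x_1y^\mu\cdots x_ny^\mu$. An overlap of $[1,t]$ with another of its translates contains no $x_i$, so it is a subword of $y^{\pm\mu}$ and lies in $\Sigma_K$. Suppose $y^\mu x_iy^\mu=\beta_0h\beta_1\in\Sigma_K$. Then $x_i$ is the first letter other than $y$ after position $\lfloor\mu/2\rfloor$ in $h\in\NF$, so $x_i\in\NF$, which is false. Hence a subword of $t$ lying in $\Sigma_K$ contains at most two of the $x_i$, and $t$ has length at least $n/2$ with respect to $\Sigma_K$.
\end{proof}

\section{Real trees and shortening}\label{Trees}

\subsection{Background}

Arcs are always non degenerate. A family of subtrees is \emph{transverse} if distinct members share no arc. We use the Rips machine in the following form.

\begin{thm}[{\cite[Theorem 5.1]{Guirardel}}]\label{Rips}
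Let a finitely generated torsion-free group $V$ act minimally and non trivially on a real tree, with trivial arc stabilizers. Suppose $V$ does not split over the trivial group relative to some finite family of elliptic subgroups. Then the tree is covered by an invariant transverse family, each arc being covered by finitely many members. Each member is either a line on which its stabilizer has dense orbits, or is dual to an arational measured foliation on a compact hyperbolic surface, whose fundamental group is its stabilizer.
\end{thm}

The simplicial pieces of the general statement do not occur here, since they would give a relative free splitting. Trees dual to foliations have the following standard properties.

\begin{fact}\label{Surface}
Let the fundamental group $S$ of a compact hyperbolic surface act on the tree $T_S$ dual to an arational measured foliation.
\begin{itemize}
\item[(i)] Arc stabilizers are trivial, and the non trivial point stabilizers are the maximal boundary subgroups.
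\item[(ii)] \cite[Section 1]{Guirardel} The tree $T_S$ is indecomposable: given arcs $I,J$, one can cover $J$ by a finite sequence of translates of $I$ in which consecutive terms share an arc. In particular orbits are dense. Inside a larger $S$-tree, if $T_S$ shares an arc with a member of an invariant transverse family, it is contained in that member.
\item[(iii)] The first return map to a transverse arc gives an arc $J\subseteq T_S$ and finitely many partial isometries of $J$, induced by elements of $S$, whose domains have total length equal to that of $J$. A non empty reduced word in them which is defined on an arc represents a non trivial element of $S$.
\item[(iv)] \cite[Section 5]{RS} Let $y\in T_S$, $\varepsilon>0$, and let $Q\subset S$ be finite. There is an automorphism $\sigma$ of $S$, restricting to a conjugation on each boundary subgroup, with $d(y,\sigma(s)y)<\varepsilon$ for all $s\in Q$.
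\end{itemize}
\end{fact}

A \emph{system of isometries} is a finite family of isometries between closed subintervals, called bases, of a finite union $D$ of compact intervals. Orbits are taken for the restrictions of the isometries to the interiors of their bases. Endpoints of $D$ and of the bases are called singular.

\begin{fact}[{\cite[Theorem 3.1 and Proposition 6.1]{GLP}}]\label{Systems}
\begin{itemize}
\item[(i)] Let $E$ be the finite set formed by the finite orbits of singular points. Then $D\setminus E$ is a disjoint union of finitely many open invariant sets $U$. Each is either a family of finite orbits, all meeting every interval of $U$, or is minimal, meaning that all its orbits are dense in $U$.
\item[(ii)] If the total length of the domains exceeds the length of $D$, some non empty reduced word in the isometries fixes an arc.
\end{itemize}
\end{fact}

\begin{thm}[{\cite[Theorems 1 and 5.3]{Horbez}}]\label{Lipschitz}
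Let a countable group $V=V_0*\dots*V_p*\F_q$, with $V_i\ne1$, act minimally and non trivially on a real tree $T$. Suppose that arc stabilizers are trivial and that each $V_i$ is elliptic. Then there are minimal simplicial metric $V$-trees $T_n$ with trivial edge stabilizers, in which each $V_i$ is elliptic, and equivariant $1$-Lipschitz maps $T_n\to T$, such that translation lengths in $T_n$ converge to those in $T$.
\end{thm}

\subsection{The tree at a given scale}

Let $G$ be an ultraproduct of word groups and let $\lambda$ be an infinite nonstandard integer. Let $\ell(g)\in[0,\infty]$ be the standard part of $|g|/\lambda$. We consider the convex subgroups
$$G_\lambda=\{g:\ell(g)<\infty\},\qquad B=G_{<\lambda}=\{g:\ell(g)=0\}.$$
The set $T=G_\lambda/B$ has the metric $d(gB,hB)=\ell(g^{-1}h)$ and the base point $o=B$. By (\ref{Additive}), $\ell$ is additive on products without cancellation. So the prefixes of $g$ trace a geodesic from $o$ to $go$, and the Gromov product of $go$ and $ho$ at $o$ is $\ell(g\wedge h)$. Thus $T$ is a real tree, on which $G_\lambda$ acts transitively. We have $u\approx v$ exactly when $[o,uo]$ and $[o,vo]$ share an arc. Moreover,
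\begin{equation}\label{ConvexFull}
\text{if }B\le H\le G_\lambda\text{ and }Ho\text{ is a subtree of }T,\text{ then }H\text{ is full.}
\end{equation}

\begin{lemma}\label{Lines}
If $g\ne1$ fixes an arc of $T$, its fixed set is a line, which we call \emph{periodic}. The stabilizer of this line is $C_{G_\lambda}(g)$, and it acts transitively by translations. Periodic lines form a transverse family. Any line on which a subgroup of $G_\lambda$ acts faithfully with dense orbits is periodic.
\end{lemma}

\begin{proof}
Up to conjugation, $g$ lies in $B$ and is cyclically reduced. Let $A=C_{G_\lambda}(g)$. By Lemma \ref{Germs}(ii), the fixed subtree of $g$ is $Ao$. As $A$ lies on the axis of $g$ and preserves its orientation, $Ao$ is an interval on which $A$ acts transitively by translations. So it is a line. By Lemma \ref{Germs}(i), two non trivial elements fixing a common arc have the same centralizer, hence the same fixed line. Since $A$ is malnormal, it is the whole stabilizer.

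For the last claim, take a point $po$ of the line and a non trivial translation $a$ in the given subgroup. The conditions $x\ne1$, $[x,a]=1$ and $n|p^{-1}xp|\le\lambda$, for $n<\omega$, are finitely satisfied by small translations. By saturation they have a solution. It fixes all the points $a^kpo$, hence the line.
\end{proof}

We say that $S\le G_\lambda$ is of \emph{surface type} if its action on its minimal subtree $T_S\subseteq T$ is as in Fact \ref{Surface}. Let $\Y$ be the family of all periodic lines and all closures $\overline{T_S}$.

\begin{lemma}\label{Transverse}
The family $\Y$ is transverse. The stabilizer of $\overline{T_S}$ is of surface type, with minimal subtree $T_S$.
\end{lemma}

\begin{proof}
By Fact \ref{Surface}(ii), $T_S$ shares no arc with a periodic line. So no non trivial element of $G_\lambda$ fixes an arc of $T_S$. Suppose $g\ne1$ and $gT_S\cap T_S$ contains an arc. We show that $V=\gen{S,g}$ is of surface type and contains $S$ with finite index.

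First, the map $S*\gen g\to V$ is not injective. Indeed, after multiplying $g$ on both sides by elements of $S$, it maps a subarc of the arc $J$ of Fact \ref{Surface}(iii) into $J$. Add this partial isometry to the first return system. By Fact \ref{Systems}(ii), a non empty reduced word fixes an arc. This word is non trivial in the free product and trivial in $V$.

Next, $V$ does not split freely relative to the boundary subgroups of $S$. Otherwise, since $S$ has no such splitting, $V=V_1*V_2$ with $S\le V_1$ and $g\notin V_1$. Write $g=ag'b$, where $a,b\in V_1$ and $g'$ begins and ends with syllables in $V_2$. If $bsa=1$ for some $s\in S$, replace $g$ by $gs=ag'a^{-1}$. In either case, normal forms in the torsion-free group $V_1*V_2$ give $V=S*\gen g$, a contradiction.

The set $VT_S$ is a subtree with trivial arc stabilizers, so Theorem \ref{Rips} applies to $V$. One member of the resulting family contains $T_S$, and it is invariant under $S$ and $g$. So $V$ is of surface type. Boundary subgroups of $S$ are elliptic, so they lie in boundary subgroups of $V$. If $S$ had infinite index, the corresponding cover would be non compact, and $S$ would split freely relative to its boundary subgroups. So the index is finite.

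Among the groups of surface type which contain $S$ with finite index, choose $S'$ with maximal index. This is possible since the index is at most $|\chi(S)|$. Then $T_{S'}=T_S$, and by the above $S'$ contains every $g$ such that $gT_S\cap T_S$ contains an arc. Hence the translates of $T_S$ form a transverse family, and $S'=\Stab(\overline{T_S})$. If two trees $T_{S_1},T_{S_2}$ share an arc, each now contains the other by Fact \ref{Surface}(ii).
\end{proof}

\subsection{A subgroup with many automorphisms}

By (W4) there is $t\in G$ with $|t|\ge\lambda^2$ all of whose self-overlaps lie in $\Sigma$. Its prefixes in $G_\lambda$ trace a ray $R\subset T$, and $gR\cap R$ contains no arc if $g\ne1$. Every arc of a tree $Y\in\Y$ overlaps one of its translates by a non trivial element, so $R$ shares no arc with $Y$. Thus the trees of $\Y$ and the translates of $R$ form a transverse family. We call its members \emph{blocks}.

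For a block $Y$, let $P_Y=\{p\in G_\lambda:po\in Y\}$. A \emph{$Y$-segment} is an element $p^{-1}q$ with $p,q\in P_Y$. Let $L\le G_\lambda$ be generated by the $Y$-segments for all blocks $Y$. It contains $B$. We fix a representative of each orbit of blocks.

\begin{lemma}\label{Presentation}
Every $g\in L$ is a product of segments whose lengths add up to $\ell(g)$, and $L$ is full.

Suppose we are given, for each representative $Y$, an automorphism $\sigma_Y$ of $\Stab(Y)$ and a map $\theta_Y:P_Y\to G_\lambda$ such that
\begin{equation}\label{Equivariant}
\theta_Y(sp\beta)=\sigma_Y(s)\theta_Y(p)\beta\qquad(s\in\Stab(Y),\ p\in P_Y,\ \beta\in B).
\end{equation}
Then $p^{-1}q\mapsto\theta_Y(p)^{-1}\theta_Y(q)$ defines a homomorphism $L\to G_\lambda$ fixing $B$ pointwise.
\end{lemma}

\begin{proof}
Consider the group generated by $B$ and by symbols $(p,q)_Y$, where $Y$ is a representative and $p,q\in P_Y$, subject to
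$$(p,q)_Y(q,r)_Y=(p,r)_Y,\qquad(p,p\beta)_Y=\beta,\qquad(sp,sq)_Y=(p,q)_Y .$$
It maps onto $L$ by $(p,q)_Y\mapsto p^{-1}q$. Write an element outside $B$ as $(p_1,q_1)_{Y_1}\cdots(p_n,q_n)_{Y_n}$ with $n$ minimal, so that $p_io\ne q_io$. Let $g_i\in L$ be the image of the product of the first $i$ factors. The arc $[g_{i-1}o,g_io]$ lies in the block $g_{i-1}p_i^{-1}Y_i$.

If two consecutive such blocks were equal, then $Y_i=Y_{i+1}$ and $s=q_ip_{i+1}^{-1}\in\Stab(Y_i)$. The two factors would then merge into $(p_i,sq_{i+1})_{Y_i}$. So consecutive blocks are distinct, and by transversality the arcs form a geodesic from $o$ to $g_no$. This geodesic lies in $Lo$. Hence $g_n\neq1$, we have a presentation of $L$, and all the claims follow, using (\ref{ConvexFull}).
\end{proof}

\begin{prop}\label{Shrink}
For every finite $Z\subset L$ and $\varepsilon>0$, there is an automorphism $\alpha$ of $L$, fixing $B$ pointwise, with $\ell(\alpha(z))<\varepsilon$ for all $z\in Z$.
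\end{prop}

\begin{proof}
Let $Y$ be a block and let $P\subset P_Y$ be finite. By Lemma \ref{Presentation}, it suffices to find $\sigma$ and a permutation $\theta$ of $P_Y$ satisfying (\ref{Equivariant}), such that $\theta(P)o$ has arbitrarily small diameter. Let $\eta>0$ be small.

If $Y=R$, write $P_R=\bigsqcup_{x\ge0}p_xB$ with $\ell(p_x)=x$, and set $\theta(p_x\beta)=p_{\eta x}\beta$.

If $Y$ is a periodic line, we may assume $o\in Y$. Let $A=\Stab(Y)$ and $A_0=A\cap B$, so that $P_Y=AB$ and $A/A_0\cong\mathbb R$. The abelian group $A_0$ is a countable intersection of internal sets. By saturation, every finitely solvable countable system of linear equations over $A_0$ is solvable in $A_0$. So $A_0$ is algebraically compact, and being pure in $A$, it is a direct factor (see \cite[Chapter VII]{Fuchs}). Let $\sigma$ be the identity on $A_0$ and multiplication by $\eta$ on a complement $\mathbb R$. Set $\theta(a\beta)=\sigma(a)\beta$.

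Finally let $Y=\overline{T_S}$ with $S=\Stab(Y)$. Write $P_Y=\bigsqcup_xSp_xB$, where $x=p_xo$ runs over representatives of the $S$-orbits in $Y$. Each stabilizer $S_x$ is trivial or a boundary subgroup. Write the elements of $P$ as $sp_x\beta$. Let $Q$ consist of the elements $s$ which occur, and of generators of the corresponding groups $S_x$. Take $y$ and $\sigma$ as in Fact \ref{Surface}(iv), for $Q$ and $\eta$. Choose $s_x\in S$ such that $\sigma$ is conjugation by $s_x$ on $S_x$. Then
$$\theta(sp_x\beta)=\sigma(s)s_xp_x\beta$$
is a well defined permutation of $P_Y$. Let $x$ be one of the points which occur. If $S_x\ne1$, then $s_xx$ is the only point of $Y$ fixed by the image of a generator of $S_x$, so $d(s_xx,y)<\eta$. If $S_x=1$, we can choose $s_x$ with this property, since orbits are dense. Thus $\theta(P)o$ lies within $2\eta$ of $y$.
\end{proof}

\subsection{Approximate lifts}

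A \emph{projection} is a homomorphism $\rho:L\to G_\lambda$ which does not increase $\ell$, and which fixes every element of $B$ and every $Y$-segment with $Y\in\Y$.

\begin{lemma}\label{Projection}
Let $k_1,\dots,k_r\in G_\lambda$, and let $l_i\ge\ell(k_i)$ be positive reals. There are $t_1,\dots,t_r\in L$ and a projection $\rho$ with $\ell(t_i)=l_i$ and $\rho(t_i)=k_i$.
\end{lemma}

\begin{proof}
Write $P_R=\bigsqcup_{x\ge0}p_xB$ as above. Put $x_i=l_1+\dots+l_i$ and $t_i=p_{x_{i-1}}^{-1}p_{x_i}$. Choose the elements $\theta_R(p_x)$ so that $\theta_R(p_{x_i})=k_1\cdots k_i$ and $x\mapsto\theta_R(p_x)o$ is $1$-Lipschitz. Apply Lemma \ref{Presentation}, with the identity on the other blocks.
\end{proof}

\begin{prop}\label{Lift}
Let $Z\subset G_\lambda$ be finite and let $\varepsilon>0$. There are a projection $\rho$ and a map $g\mapsto g'$ from $Z$ to $L$ such that:
\begin{itemize}
\item $\rho(g')=g$ and $\ell(g')\le\ell(g)+\varepsilon$;
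\item $g'=g$ if $g\in B$;
\item $g_1'g_2'=g_3'$ whenever $g_1g_2=g_3$.
\end{itemize}
\end{prop}

\begin{proof}
If $g_1g_2=g_3$, then $g_1=a\circ c$, $g_2=c^{-1}\circ b$ and $g_3=a\circ b$ for some $a,b,c\in G_\lambda$. So after enlarging $Z$ to a finite symmetric set, it is enough to preserve inverses and the relations of the form $g=g_1\circ g_2$.

For each pair $g^{\pm1}\in Z\setminus B$, take a copy $D_g$ of $[o,go]$, the interval $D_{g^{-1}}$ being $D_g$ reversed. A relation $g=g_1\circ g_2$ embeds $D_{g_1}$ and $D_{g_2}$, when they are defined, as complementary subintervals of $D_g$. We get a system of isometries on $D=\bigsqcup D_g$, induced by elements of $G_\lambda$. Let $E$ be as in Fact \ref{Systems}(i). Choosing prefixes above the points of $E$, we write each $g\in Z\setminus B$ as a product of \emph{pieces}, one for each interval of $D_g\setminus E$. For $g^{-1}$ we use the inverse pieces.

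Cut a relation $g=g_1\circ g_2$ at the points of $E\cap D_g$. As $E$ is invariant, we get for each piece $e$ of $g$ a relation
\begin{equation}\label{PieceRel}
e=\beta e_1\beta'\qquad\text{or}\qquad e=\beta e_1e_2\beta',\qquad\beta,\beta'\in B.
\end{equation}
Here $e_1,e_2$ are pieces belonging to the same set $U$ as $e$. The second form occurs only if the interval of $e$ contains the singular point where $D_{g_1}$ meets $D_{g_2}$. The product of these relations gives back $g=g_1g_2$, using only identities in $B$.

It is therefore enough to treat each $U$ separately. We must lift its pieces to $L$, increasing their lengths arbitrarily little and preserving the relations (\ref{PieceRel}). We will use finitely many elements $t_i$ with prescribed lengths and images. Lemma \ref{Projection} provides them for all the sets $U$ at once, with a single projection $\rho$.

\smallskip\noindent
\emph{Case 1: $U$ is a family of finite orbits.} Then $U$ contains no singular point, so only the first form of (\ref{PieceRel}) occurs. Use some of these relations to express all pieces of $U$ as $\beta e_0^{\pm1}\beta'$, for one piece $e_0$. The remaining relations become $e_0=\beta e_0^{\pm1}\beta'$.

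The minus sign is impossible. It would make $\beta e_0^{-1}$ reverse the arc $[o,e_0o]$, whereas by Lemma \ref{Lines} this element acts by translation on the fixed line of its square. If a relation $e_0=\beta e_0\beta'$ has $\beta\ne1$, then $[o,e_0o]$ lies in a periodic line $Y$. All pieces of $U$ are then $Y$-segments, and we set $e'=e$. Otherwise no relation remains, and we take $e_0'\in L$ with $\rho(e_0')=e_0$ and $\ell(e_0')=\ell(e_0)$.

\smallskip\noindent
\emph{Case 2: $U$ is minimal, and some arc of $U$ lies in a tree of $\Y$.} By minimality, every point of $U$ has a neighbourhood lying in a tree of $\Y$. These trees are closed and transverse, so each piece of $U$ is a $Y$-segment for some $Y\in\Y$. We set $e'=e$.

\smallskip\noindent
\emph{Case 3: $U$ is minimal, and no arc of $U$ lies in a tree of $\Y$.} Let $B_0\le B$ be a non trivial finitely generated group containing the coefficients of (\ref{PieceRel}). Let $V$ be generated by $B_0$ and the pieces $e$ of $U$. The $V$-translates of the arcs $[o,eo]$ form a subtree $T_V$ which shares no arc with any tree of $\Y$. In particular its arc stabilizers are trivial. So $o$ is the only point of $T_V$ fixed by $B_0$, and the action is minimal and non trivial.

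Let $V=V_0*\dots*V_p*\F_q$ be a Grushko decomposition relative to $B_0\le V_0$. Each $V_i$ is elliptic, since otherwise Theorem \ref{Rips} and Lemma \ref{Lines} would give an arc of $T_V$ in a tree of $\Y$. Let $f_n:T_n\to T_V$ be given by Theorem \ref{Lipschitz}, and let $o_n\in T_n$ be the vertex fixed by $V_0$. Then $f_n(o_n)=o$. For $\beta\in B_0\setminus\{1\}$, the translation length of $\beta e\beta e^{-1}$ is $2d(o_n,eo_n)$ in $T_n$ and $2\ell(e)$ in $T_V$. We can therefore fix $n$ so that $d(o_n,eo_n)$ is as close as we wish to $\ell(e)$, for all pieces $e$ of $U$.

Choose representatives $x$ of the orbits of vertices of $T_n$, including $o_n$. Choose $p_x\in G_\lambda$ with $p_xo=f_n(x)$ and $p_{o_n}=1$. In the $i$-th orbit of edges, choose an edge from $x$ to $v_iy$, where $x,y$ are representatives and $v_i\in V$. Let $l_i$ be its length and put $k_i=p_x^{-1}v_ip_y$. Then $\ell(k_i)\le l_i$, so we may take $t_i$ as in Lemma \ref{Projection}.

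View $V$ as the fundamental group of the graph of groups $T_n/V$, based at the image of $o_n$. Its edge groups are trivial. So we define a homomorphism $f:V\to L$ by sending the $i$-th edge to $t_i$, and each $v\in\Stab_V(x)$ to $p_x^{-1}vp_x\in B$. It fixes $B_0$, and satisfies $\rho(f(v))=v$ and $\ell(f(v))\le d(o_n,vo_n)$. We set $e'=f(e)$.
\end{proof}

\section{Elementary subgroups}\label{Elem}

The goal of this section is the following result.

\begin{thm}\label{Full}
Every full subgroup of an ultraproduct of word groups is elementary.
\end{thm}

We first pass to the limit in Proposition \ref{Lift}, keeping the notation of Section \ref{Trees}. In any ultrapower $G^\sharp$ we have $B^+=G^\sharp_{<\lambda}$, and $T$ is a subtree of $T^\sharp=G^\sharp_\lambda/B^+$. The orbit of $o$ under $\gen{G_\lambda,B^+}$ is a connected union of translates of $T$. By (\ref{ConvexFull}),
\begin{equation}\label{OneScale}
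\gen{G_\lambda,B^+}\text{ is full in }G^\sharp .
\end{equation}

\begin{prop}\label{Limit}
There are an ultrapower $G^\sharp$ and a homomorphism $j:G_\lambda\to G^\sharp_\lambda$ with values in the ultrapower of $L$, such that $\gen{j(G_\lambda),B^+}$ is full and $j$ extends to an isomorphism
$$\gen{G_\lambda,B^+}\to\gen{j(G_\lambda),B^+}$$
fixing $B^+$ pointwise.
\end{prop}

\begin{proof}
The pairs $\nu=(Z,\varepsilon)$ form a directed set. Take an ultrafilter containing its final segments. Let $\rho_\nu$ and $g\mapsto g_\nu$ be given by Proposition \ref{Lift}, and set $j(g)=(g_\nu)_\nu$. Then $j$ is a homomorphism which fixes $B$ and preserves $\ell$. It induces an isometric embedding $T\to T^\sharp$, so $\gen{j(G_\lambda),B^+}$ is full, as in (\ref{OneScale}).

We claim that for $h,k\in G_\lambda\setminus B$ and $\beta\in B^+$,
$$j(h)\approx\beta j(k)\quad\Longrightarrow\quad h\approx\beta k .$$
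Granting this, the map $G_\lambda\otimes_BB^+\to\gen{j(G_\lambda),B^+}$ sends reduced expressions to reduced expressions, and we conclude by Proposition \ref{Normal}(ii).

To prove the claim, replace $h$ and $k$ by prefixes outside $B$ so that $j(h)o=\beta j(k)o$. Write $\beta=(\beta_\nu)$. For almost all $\nu$, the element $\beta_\nu$ lies in $G_\lambda$ and sends a point of $[o,k_\nu o]$ to a point of $[o,h_\nu o]$. Both points lie in $Lo$, so $\beta_\nu\in L$. Put $\gamma_\nu=\rho_\nu(\beta_\nu)$ and $\gamma=(\gamma_\nu)$. Projections do not increase $\ell$, so $\gamma\in B^+$ and $ho=\gamma ko$. It remains to show that $\beta=\gamma$.

By Proposition \ref{Normal}(i), there is $m\in B$ with $h\approx mk$, such that $m^{-1}\gamma$ is trivial or commutes with some $m_0\in B\setminus\{1\}$ satisfying $m_0k\approx k$. In the latter case $m^{-1}\gamma_\nu$ is, for almost all $\nu$, a segment of the periodic line of $m_0$. So in both cases $\gamma_\nu\in L$ and $\rho_\nu(\gamma_\nu)=\gamma_\nu$. Hence $\kappa_\nu=\gamma_\nu^{-1}\beta_\nu$ lies in $\ker\rho_\nu$.

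We have $j(h)\approx mj(k)$, and in the latter case $m_0j(k)\approx j(k)$. By Lemma \ref{Germs}(i), $j(h)\approx\gamma j(k)$. So $\gamma^{-1}\beta$ fixes an initial arc of $[o,j(k)o]$. Replacing $k$ by a prefix once more, we may assume that it fixes $j(k)o$, with $l=\ell(k)>0$. For almost all $\nu$, the element $\kappa_\nu$ moves both $o$ and $k_\nu o$ by less than $l/3$.

If $\kappa_\nu$ were hyperbolic in $T$, its translation length would be less than $l/3$, and both points would be within $l/6$ of its axis. Then $\ell(\kappa_\nu^{n}k_\nu)<l$ for some $n\in\mathbb Z$, and applying $\rho_\nu$ would give $\ell(k)<l$. So $\kappa_\nu$ is elliptic, and fixes the midpoint of $[o,\kappa_\nu o]$, which lies in $Lo$. It is thus conjugate in $L$ to an element of $B\cap\ker\rho_\nu=1$. Hence $\beta=\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Full}]
Assume that all full subgroups of all ultraproducts of word groups are $k$-elementary. Let $H\le G$ be full, and let $\pi(z,h)$ be a $\Pi_k$ formula, with $h\in H$, which has a solution in $G$. We must find a solution lying in $H$.

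Enlarging the generating sets of the factors, we may add to $\Sigma$ the subwords of the entries of $h$ and of their inverses. The subgroup $H$ is still full. Let $z$ be a shortest solution, and let $\lambda=|z|$. If $\lambda$ is finite, then $z\in\gen\Sigma\subseteq H$. So suppose that $\lambda$ is infinite. Then $h\in B=G_{<\lambda}$.

The two subgroups in Proposition \ref{Limit} are $k$-elementary in $G^\sharp$, and the isomorphism between them sends $(z,h)$ to $(j(z),h)$. Therefore $G^\sharp\models\pi(j(z),h)$. By \L{}o\'s's theorem there is $z'\in L$ with $G\models\pi(z',h)$. The subgroup $L$ is full, hence $k$-elementary. So $G\models\pi(\alpha(z'),h)$ for every automorphism $\alpha$ of $L$ fixing $B$. By Proposition \ref{Shrink} we can make $\alpha(z')$ shorter than $\lambda$, a contradiction.
\end{proof}

\begin{cor}\label{Bound}
For every formula $\phi(z,x)$ there is $m<\omega$ with the following property. If $(K,\Sigma)$ is a word group, $h$ is a tuple from $\Sigma$ and $K\models\exists z\,\phi(z,h)$, then $K\models\phi(z,h)$ for some $z$ with $|z|\le m$.
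\end{cor}

\begin{proof}
Otherwise, take an ultraproduct of counterexamples for $m=1,2,\dots$. Its elements of finite length form a convex subgroup which is not elementary.
\end{proof}

\begin{cor}\label{ConvexIndep}
Let $M$ be a convex subgroup of a nonstandard free group $\NF$, and let $\NF^\sharp$ be an ultrapower of $\NF$. Then $M\prec\NF$, $M^+\prec\NF^\sharp$ and $M^+\ind{M}\NF$.
\end{cor}

\begin{proof}
The first two claims are cases of Theorem \ref{Full}. If a formula over $\NF$ has a solution in $M^+$, its shortest solution in $\NF$ lies in $M$. Now use Fact \ref{Forking}(i).
\end{proof}

\section{Forking over models}\label{Main}

We first show that an arbitrary base model can be enlarged to a convex one without creating dependence.

\begin{lemma}\label{Place}
Let $M$ be a model and suppose $b\ind{M}c$. There are a nonstandard free group $\NF\prec\MM$ containing $b$, and a convex subgroup $M_0$ of $\NF$ containing $M$, such that $b\ind{M}M_0$ and $c\ind{M}\NF$.
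\end{lemma}

\begin{proof}
Let $\phi(x,y)$ and $\delta(y,u)$ be formulas, where $y$ has $s$ entries, and let $q$ be given by Theorem \ref{Known}(iii) for $\phi$. We claim that the following holds in $\F$, for all $e$ and $r$.

\smallskip\noindent
$(**)$ If any $q$ of the formulas $\phi(x,a)$ with $\delta(a,e)$ have a common solution, then all those with $|a|\le r$ have a common solution.
\smallskip

Indeed, let $e\in\F_n$ with $n\ge2$. The set $\{\phi(x,a):\MM\models\delta(a,e)\}$ is consistent and invariant under automorphisms fixing $\F_n$. So its finite conjunctions do not fork over $\F_n$, and have solutions in $\F_n$. Choose a solution in $\F_n$ for the finitely many $a\in\F_{n+rs}$ with $\delta(a,e)$ and $|a|\le r$. Any $a$ with $|a|\le r$ is sent into $\F_{n+rs}$ by a permutation of the basis fixing $\F_n$, so this solution works for all of them.

Take an ultrapower $\NF$ of $\F$ which is $|M|^+$-saturated for internal sets, and embed $M$ elementarily in it. Choose $r$ such that $M$ lies in $M_0=\NF_{<r}$. For each $\phi$, let $\delta_\phi(y,e_\phi)$ be the $\phi$-definition of $tp(b/M)$, and consider the internal condition
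$$\forall y\ \big(|y|\le r\text{ and }\delta_\phi(y,e_\phi)\ \Rightarrow\ \phi(x,y)\big).$$
It is satisfiable, by transfer of $(**)$. Finitely many non vacuous such conditions follow from the one for $\bigwedge_i\phi_i(x,y_i)$. So they all hold for some $b'\in\NF$, which then realizes the non forking extension of $tp(b/M)$ to $M_0$. Embed $\NF$ elementarily in $\MM$ over $M$, sending $b'$ to $b$, so that $\NF\ind{Mb}c$. By transitivity, $c\ind{M}\NF$.
\end{proof}

\begin{thm}\label{Generated}
Let $N_1,N_2$ be models containing a model $M$, with $N_1\ind{M}N_2$. Then $\gen{N_1,N_2}$ is an elementary subgroup of $\MM$.
\end{thm}

\begin{proof}
Assume that $\gen{N_1,N_2}$ is $k$-elementary for all such triples of models. Let $\pi(z,x,y)$ be a $\Pi_k$ formula, and let $b\in N_1$ and $c\in N_2$ be such that $\pi(z,b,c)$ has a solution. We must find a solution in $\gen{N_1,N_2}$.

Take $\NF$ and $M_0$ as in Lemma \ref{Place}. We call a convex subgroup $M'\supseteq M_0$ of $\NF$ \emph{good} if $\pi(z,b,c)$ has a solution in $\gen{\NF,\gamma}$ for some tuple $\gamma$ with $c\gamma\ind{M'}\NF$. Clearly $\NF$ is good. Steps 1 and 2 show that goodness is detected by a single formula, and Step 3 that $M_0$ is good.

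\medskip\noindent
\emph{Step 1. There is a tuple of words $w(x',y')$ such that, for every good $M'$, there is a solution $w(n,\gamma)$ with $n\in\NF$ and $c\gamma\ind{M'}\NF$.}

Let $m\ge1$ be given by Corollary \ref{Bound} for $\pi$. Let each entry of $w$ be a product of $m$ factors of the form $y'_ix'_jy'_l$, all variables being distinct. If $M'=\NF$, any solution has the required form.

Otherwise, let $\gamma$ witness that $M'$ is good. By Fact \ref{Forking}(iv) there is an ultrapower $\NF^\sharp\prec\MM$ with $c\gamma\in(M')^+$. The group $K=\gen{\NF,(M')^+}$ contains a solution. It is $k$-elementary, by Corollary \ref{ConvexIndep} and the induction hypothesis. By Proposition \ref{AmalgamWord} it is a word group, and $b,c$ are tuples from $\Sigma_K$. So there is a solution whose entries are products of $m$ elements of $\Sigma_K$. It has the required form, since $(M')^+\ind{M'}\NF$.

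\medskip\noindent
\emph{Step 2. There is a formula $\xi(u)$ over $Mb$ such that $M'$ is good if and only if $\xi$ has a solution in $M'$.}

Put $\theta(x,x',y,y')=\pi(w(x',y'),x,y)$. Let $\delta(x,x',u)$ be given by Fact \ref{Forking}(ii), for $\theta$ and types in the variables $yy'$. Let $q$ be given by Theorem \ref{Known}(iii), for $\theta$ viewed as a formula in $y'$. Writing $a_i$ for copies of the variables $xx'$, let $\chi(a_1,\dots,a_q)$ be the definition of $tp(c/M)$ for the formula $\exists y'\bigwedge_{i\le q}\theta(a_i,y,y')$. We let $\xi(u)$ be the conjunction of
$$\exists x'\,\delta(b,x',u)\qquad\text{and}\qquad\forall a_1\dots a_q\Big(\bigwedge_i\delta(a_i,u)\to\chi(a_1,\dots,a_q)\Big).$$

Suppose $M'$ is good, and take $n,\gamma$ as in Step 1. Let $\delta(x,x',e)$, with $e\in M'$, be the $\theta$-definition of $tp(c\gamma/M')$. For $a\in\NF$ we have $\delta(a,e)\Leftrightarrow\theta(a,c,\gamma)$. Since $c\ind{M}\NF$, it follows that $\NF\models\xi(e)$.

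For the converse we prove a statement which will be used again.

\smallskip\noindent
$(\dagger)$ Let $M'\supseteq M$ be a model, and let $e\in M'$ satisfy $\xi$. If $\delta(b,n,e)$ holds and $c\ind{M}M'bn$, then $\theta(b,n,c,y')$ does not fork over $M'c$.
\smallskip

Indeed, $tp(bn/M'c)$ does not fork over $M'$, so it is stationary. Let $(a_i)_{i<\omega}$ be an independent sequence of its realizations. Each $a_i$ satisfies $\delta(a_i,e)$, and the sequence is independent from $c$ over $M$. By $\xi(e)$, any $q$ of the formulas $\theta(a_i,c,y')$ have a common solution. So they are all consistent, and $(\dagger)$ follows from Fact \ref{Forking}(iii).

Now let $M'\supseteq M_0$ be convex and let $e\in M'$ satisfy $\xi$. Choose $n\in\NF$ with $\delta(b,n,e)$. By $(\dagger)$ there is $\gamma$ with $\theta(b,n,c,\gamma)$ and $\gamma\ind{M'c}\NF$. Then $c\gamma\ind{M'}\NF$, so $M'$ is good.

\medskip\noindent
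\emph{Step 3. The formula $\xi$ has a solution in $M_0$.}

Let $e$ be a shortest solution of $\xi$ in $\NF$, and suppose $e\notin M_0$. Then $\lambda=|e|$ is infinite and $B=\NF_{<\lambda}$ contains $M_0$. By Step 2, $\NF_\lambda$ is good and $B$ is not.

Take $n,\gamma$ as in Step 1 for $\NF_\lambda$. Let $\psi(y,y')$ be the $\theta$-definition of $tp(bn/\NF_\lambda)$, so that $\psi(c,\gamma)$ holds. As $c\ind{B}\NF$, there is an ultrapower $\NF^\sharp\prec\MM$ with $c\in B^+$. The group $J=\gen{\NF_\lambda,B^+}$ is elementary, by (\ref{OneScale}) and Theorem \ref{Full}. It contains $c$ and the parameters of $\psi$, so $\psi(c,\gamma')$ holds for some $\gamma'\in J$.

Since $J\subseteq(\NF_\lambda)^+$, we have $c\gamma'\ind{\NF_\lambda}\NF$, and therefore $\theta(b,n,c,\gamma')$. So $w(n,\gamma')$ is a solution of $\pi(z,b,c)$ in $\gen{\NF,B^+}$. As $B^+\ind{B}\NF$, the group $B$ is good, a contradiction.

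\medskip\noindent
\emph{Step 4. Conclusion.}

The formula $\xi$ is over $Mb$, and $M_0\ind{M}b$. So by Step 3 it has a solution $e\in M$. Since $N_1$ is a model, there is $n\in N_1$ with $\delta(b,n,e)$. By $(\dagger)$ applied to $M'=M$, the formula $\theta(b,n,c,y')$ does not fork over $Mc$. It thus has a solution $\gamma$ in the model $N_2$. Then $w(n,\gamma)\in\gen{N_1,N_2}$ is a solution of $\pi(z,b,c)$.
\end{proof}

It remains to identify the group generated.

\begin{prop}\label{Iso}
Under the hypotheses of Theorem \ref{Generated}, the natural map $N_1\otimes_MN_2\to\gen{N_1,N_2}$ is an isomorphism.
\end{prop}

\begin{proof}
Let $b\in N_1$ and $c\in N_2$, and let $w$ be a word with $w(b,c)=1$ in $\MM$. Take $\NF$ and $M_0$ as in Lemma \ref{Place}, and an ultrapower $\NF^\sharp\prec\MM$ with $c\in M_0^+$. By Proposition \ref{Normal}(ii), $w(b,c)=1$ in $\NF\otimes_{M_0}M_0^+$.

This equality follows from finitely many defining relations. So there are tuples $e\in M_0$, $b'\in\NF$ and $c'\in M_0^+$, satisfying finite systems of equations and inequations $\Phi_1(b,b',e)$ and $\Phi_2(c,c',e)$, with the following property. The equality $w(b,c)=1$ is a formal consequence of the equations in $\Phi_1,\Phi_2$ and of some relations $[b'_i,c'_j]=1$. For each of the latter, the systems state that $b'_i$ and $c'_j$ commute with the same non trivial entry of $e$.

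As $M_0\ind{M}bc$, the conjunction of $\exists x'\,\Phi_1(b,x',u)$ and $\exists y'\,\Phi_2(c,y',u)$ has a solution $u$ in $M$. We can then choose $x'$ in $N_1$ and $y'$ in $N_2$. The same derivation shows that $w(b,c)=1$ in $N_1\otimes_MN_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AmalgamIntro}]
Embed $N_1$ and $N_2$ elementarily in $\MM$ over $M$, so that they are independent over $M$. By Proposition \ref{Iso} and Theorem \ref{Generated}, they generate a copy of $N_1\otimes_MN_2$ which is elementary in $\MM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ForkIntro}]
If $b\ind{M}c$, the existence of non forking extensions gives models $N_1\supseteq Mb$ and $N_2\supseteq Mc$ with $N_1\ind{M}N_2$. Theorem \ref{Generated} and Proposition \ref{Iso} give the required subgroup. Conversely, by Theorem \ref{AmalgamIntro} the factors of $N_1\otimes_MN_2$ are independent over $M$ in this group, hence in every elementary extension of it.
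\end{proof}

\begin{proof}[Proof of Corollary \ref{SetsIntro}]
(i) Suppose $b\ind{A}c$, and let $M\supseteq A$ be a model. Choose $b'$ realizing $tp(b/Ac)$ with $b'\ind{Ac}M$. Then $b'\ind{M}c$. Conversely, take a model $M\supseteq A$ with $M\ind{A}c$. By transitivity, $b'\ind{M}c$ implies $b'\ind{A}c$. In both directions we conclude by Theorem \ref{ForkIntro}.

(ii) By Theorem \ref{AmalgamIntro} and induction, the $k$-fold amalgam is an elementary extension of $N$ in which $c_1,\dots,c_k$ are independent realizations of $tp(c/M)$. By Fact \ref{Forking}(iii), the condition says that $\phi(x,c)$ forks over some model $M\supseteq A$. This implies that it forks over $A$. Conversely, if it forks over $A$, it forks over any model $M\supseteq A$ with $M\ind{A}c$.
\end{proof}

\section{Examples and further remarks}\label{Rem}

We begin with Pillay's problem in its original form.

\begin{cor}\label{PillayCor}
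Let $N_1,N_2$ be elementary extensions of a model $M$ of $T_{fg}$. Then $N_1*_MN_2$ is an elementary extension of $N_1$ and $N_2$ if and only if, for every $m\in M\setminus\{1\}$, at least one of $C_{N_1}(m)$ and $C_{N_2}(m)$ equals $C_M(m)$.
\end{cor}

\begin{proof}
If the condition holds, then $N_1*_MN_2=N_1\otimes_MN_2$ and Theorem \ref{AmalgamIntro} applies. If it fails for $m$, the centralizer of $m$ in $N_1*_MN_2$ is not abelian, so this group is not a model of $T_{fg}$.
\end{proof}

\begin{ex}
\begin{itemize}
\item[(i)] The condition of Corollary \ref{PillayCor} holds, whatever $N_2$ is, if the centralizers in $N_1$ are cyclic. It fails if $N_1$ and $N_2$ are both $|M|^+$-saturated.
\item[(ii)] In Theorem \ref{ForkIntro}, the amalgam must be required to be elementary. Let $M=\F_2$ and $\F_4=M*\gen{x,y}$. The free factors $N_1=M*\gen x$ and $N_2=M*\gen{xy^2}$ generate $N_1\otimes_MN_2$. But $y^2$ has no square root in this subgroup, so by Theorem \ref{Generated} they are not independent over $M$.
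\end{itemize}
\end{ex}

Theorem \ref{Generated} also computes algebraic closures: if $N_1\ind{M}N_2$, then $acl(N_1\cup N_2)=\gen{N_1,N_2}$. In particular the value of a definable function at independent tuples $b\in N_1$ and $c\in N_2$ is a word in elements of $N_1$ and $N_2$.

Finally, Tent asked whether the stability of $T_{fg}$ can be deduced from an algebraic description of forking, and it is observed in \cite{PS1} that this calls for a description valid in saturated models. Theorem \ref{ForkIntro} provides such a description. However, Section \ref{Main} uses Theorem \ref{Known}, so we do not obtain a new proof of stability. The proof of Theorem \ref{Full} does not use Theorem \ref{Known}, and it would be interesting to remove it from the rest of the argument as well.

\end{document}
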